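\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\Co}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\e}{\epsilon}
\newcommand{\z}{\zeta}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}

\begin{document}

\title[Strong Uniqueness]{Strong Uniqueness in Hypo-Analytic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

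\begin{abstract}
A continuous solution on a hypo-analytic manifold which vanishes to infinite
order along a smooth noncharacteristic submanifold, of any codimension, vanishes
near that submanifold. In particular, a smooth CR function on a hypersurface is
locally determined by its Taylor series along any smooth transverse curve. This
removes the analyticity hypotheses from theorems of Rosay and of
Baouendi--Treves. The result is proved for solutions on wedges, by way of a
microlocal uniqueness theorem. Two stronger statements, both true for analytic
curves, are shown to be false for smooth ones.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A CR function on a generic submanifold $M$ of $\C^m$ is locally determined by its
values on any submanifold of $M$ which is itself generic in $\C^m$. Such a
submanifold has dimension at least $m$. The Cauchy problem is noncharacteristic
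on much smaller ones: if $M$ is a hypersurface, a single curve transverse to the
complex tangent spaces is noncharacteristic. On such a submanifold one has to
prescribe all derivatives, and uniqueness means that a CR function vanishing
there to infinite order vanishes nearby.

Rosay \cite{ro} proved this for real-analytic transverse curves in
hypersurfaces. Baouendi and Treves \cite{bt} proved it in all hypo-analytic
manifolds, for Lipschitz solutions, when the noncharacteristic submanifold is
hypo-analytic, that is, cut out by holomorphic equations. These papers leave open
whether any analyticity of the submanifold is needed. There are results for
smooth curves under additional hypotheses \cite{da}, but to my knowledge the
question has not been answered even for a curve in the unit sphere of $\C^2$.
Here it is answered for all hypo-analytic manifolds, and also for solutions which
are defined only on a wedge.

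The framework is that of Eastwood and Graham \cite{eg}. Let $M$ be a
hypo-analytic manifold with involutive bundle $\V\subset\C TM$, and let
$T^\circ$ be the set of real covectors annihilating $\V$. Smooth means
$C^\infty$, and all submanifolds are smooth. A submanifold $N$ is
\emph{noncharacteristic} if no nonzero element of $T^\circ$ is conormal to it, or
equivalently if
$$T_pM=T_pN+\Re\V_p\qquad\text{for all }p\in N.$$
A submanifold $E$ is \emph{strongly noncharacteristic} if
$\C T_pM=\C T_pE+\V_p$ for all $p\in E$. A wedge $\W\subset M$ with such an edge
$E$ has at each $p\in E$ a set of directions $\G_p(\W)\subset T_pM$. Following
\cite{eg}, put
\begin{gather*}
\V^E_p=\{L\in\V_p:\Re L\in T_pE\},\qquad
\G^\V_p(\W)=\{L\in\V_p^E:\Im L\in\G_p(\W)\},\\
\G^T_p(\W)=\{\Re L:L\in\G^\V_p(\W)\}.
\end{gather*}
A function $u$ is called \emph{flat} along $N$ if locally
$|u|\leq C_k\dist(\cdot,N)^k$ for every $k$. For smooth $u$ this says that all
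derivatives vanish on $N$.

\begin{theorem}\label{main}
Let $M$ be a hypo-analytic manifold, let $N\subset M$ be a noncharacteristic
submanifold, and let $p\in N$.
\begin{enumerate}
\item A continuous solution of $\V$ near $p$ which is flat along $N$ vanishes in
a neighborhood of $p$.
\item Let $\W$ be a wedge with strongly noncharacteristic edge $E\supset N$, and
suppose that $T_pN\cap\G^T_p(\W)\neq\emptyset$. If $u$ is continuous on
$\W\cup E$, is a solution of $\V$ on $\W$, and $u|_E$ is flat along $N$, then $u$
vanishes near $p$.
\end{enumerate}
\end{theorem}

No assumption is made on the Levi form, on minimality, or on the dimension of
$T^\circ$. Part 1 is the case of Part 2 in which $E$ is open. At the other
extreme, $N=E$, Part 2 is the continuous case of the uniqueness statement
\cite[Proposition 2.4]{eg}. The condition on the directions cannot be dropped.
For the wedge $\R^m+iC$ in $\C^m$ one has $\G^T=C$. If a linear subspace
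$N\subset\R^m$ misses the open convex cone $C$, there is a covector $\s$ which is
zero on $N$ and positive on $C$, and then $\exp(-(-i\s\cdot z)^{-1/2})$ is flat
along $N$.

Theorem~\ref{main} rests on the following statement about the hypo-analytic
wave-front set of \cite{bct}.

\begin{theorem}\label{micro}
Let $f$ be a continuous solution on a hypo-analytic manifold $E$, and let $\g$ be
a smooth curve in $E$ with $\g(0)=p$. Suppose that
$$\s(\dot\g(0))>0\qquad\text{for all }\s\in WF^E_p(f).$$
If $f$ is flat along $\g$, then $f$ vanishes near $p$.
\end{theorem}

For real-analytic curves more is true. Boman's local vanishing theorem \cite{bo},
a microlocal form of a theorem of Baouendi and Zachmanoglou \cite{bz}, shows that
on $\R^m$ it is then enough to have $\s(\dot\g(0))\neq0$. Also, a real-analytic
transverse curve in the sphere bounds a complex curve in the ball, so that
flatness on a subset of positive length is enough. Neither statement survives the
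passage to smooth curves.

\begin{theorem}\label{examples}\hfill
\begin{enumerate}
\item There are a smooth transverse arc in the unit sphere of $\C^2$ and a
function $f\not\equiv0$, holomorphic in the ball and smooth on its closure, all
of whose derivatives vanish on a subset of the arc of positive length.
\item There are a smooth curve $\g$ in $\R^2$ and a smooth function $f$, flat
along $\g$, such that $\s(\dot\g)\neq0$ for all $\s$ in the analytic wave-front
set of $f$ over $\g$, and yet $\g(0)\in\operatorname{supp}f$.
\end{enumerate}
\end{theorem}

The second example shows that Theorem~\ref{main} is not a formal consequence of
the inclusion $WF(u)\subset T^\circ$, as theorems of Holmgren type are.

The proof of Theorem~\ref{micro} is accordingly not linear. The function $f$
extends to a holomorphic function $F$ on a wedge in $\C^m$, and $\g$ bounds an
almost holomorphic half-disc in this wedge. Restricting $F$ to the half-disc
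gives no information, since the error in the Cauchy--Riemann equation is flat and
so is $F$. We replace $F$ by a holomorphic substitute for a small power $F^\e$.
This function is still small near $\g$, but it equals $1$ at a chosen point and
obeys bounds independent of $F$, and these properties are incompatible. The
device of extracting such roots by weighted $L^2$ estimates is due to Bombieri
\cite{bom}; we use it in the form given by Demailly \cite{de}, based on the
theorem of Ohsawa and Takegoshi \cite{ot}. To obtain Theorem~\ref{main} we fold
the wedge into a manifold without boundary and work on its orbits. There
Tumanov's theorem \cite{tu} and the constraint on the wave-front set found in
\cite{eg} together produce a curve in $N$ to which Theorem~\ref{micro} applies.

The results quoted from the literature are stated in \S\ref{background}.
Theorems~\ref{micro} and~\ref{main} are proved in \S\ref{unique}, where they are
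also specialized to hypersurfaces. The examples are constructed in \S\ref{ex}.

\section{Wedges, Wave-front Sets and Orbits}\label{background}

General references for this section are \cite{t}, \cite{bct} and
\cite[\S2]{eg}. A hypo-analytic structure on a manifold $M$ of dimension $m+n$ is
given locally by a smooth map $Z=(Z_1,\dots,Z_m)$ to $\C^m$ with
$dZ_1\wedge\dots\wedge dZ_m\neq0$, two such maps being related by a
biholomorphism. The bundle $\V$, of rank $n$, is the common kernel of the $dZ_j$,
and a solution is a distribution annihilated by its sections. By the
Baouendi--Treves approximation theorem \cite[Chapter II]{t}, a continuous
solution is locally a uniform limit of polynomials in $Z$. Its restriction to a
submanifold to which $\V$ is tangent is therefore again annihilated by $\V$.

The restriction of $Z$ makes a strongly noncharacteristic submanifold into a
hypo-analytic manifold. If its dimension is $m$ it is called maximally real, and
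$Z$ identifies it locally with a maximally real submanifold of $\C^m$.

Locally, a wedge with edge $E$ has the form $\W=\{(y,t):t\in\Co\}$. Here $(y,t)$
are coordinates in which $E=\{t=0\}$, and $\Co\subset\R^l\setminus\{0\}$ is an
open convex cone. Then $\G_p(\W)=\{v\in T_pM:dt(v)\in\Co\}$. We allow $l=0$, with
the conventions $\W=E$ and $\G_p(\W)=T_pM$. If $E$ is strongly noncharacteristic,
the spaces $\V^E_p$ form a real vector bundle over $E$ \cite[Lemma 2.1]{eg}. The
basic uniqueness theorem is the following
(\cite[Corollary II.3.7]{t}, \cite[Proposition 2.4]{eg}).

\begin{proposition}\label{cauchy}
Let $E$ be strongly noncharacteristic and let $p\in E$. A solution defined near
$p$, or on a wedge with edge $E$, whose trace or boundary value on $E$ vanishes
near $p$, itself vanishes near $p$.
\end{proposition}

The wave-front set $WF^E_p(f)$ of a solution $f$ on a hypo-analytic manifold $E$
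is a closed cone in $T_p^\circ E\setminus\{0\}$. For every maximally real
$X\subset E$ through $p$, restriction of covectors maps it bijectively onto
$WF^X_p(f|_X)$. It is empty exactly when $f$ is a holomorphic function of $Z$
near $p$. After an affine change of $Z$ we may write
\begin{equation}\label{graph}
X=\{x+i\Upsilon(x)\}\subset\C^m,\qquad p=0,\quad\Upsilon(0)=0,\quad d\Upsilon(0)=0,
\end{equation}
so that $T_pX=\R^m$. For an open convex cone $C\subset\R^m\setminus\{0\}$ put
$$W(C,r)=\{x+i\Upsilon(x)+i\eta:\ |x|<r,\ |\eta|<r,\ \eta\in C\}.$$
The wave-front set at $p$ of the boundary value of a holomorphic function on
$W(C,r)$ consists of covectors which are nonnegative on $C$. We need the converse
(\cite{bct}, restated in \cite[Proposition 2.5]{eg}), together with the fact that
continuous boundary values are attained continuously on smaller wedges
\cite[Chapter VII]{ber}.

\begin{proposition}\label{extend}
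Let $f$ be continuous on $X$, and let $0\neq v\in T_pX$ satisfy $\s(v)>0$ for all
$\s\in WF^X_p(f)$. Then for some $C\ni v$ and $r>0$ there is a bounded
holomorphic function on $W(C,r)$ which is continuous up to $X$ and has boundary
value $f$.
\end{proposition}

The next statement is Part 1 of \cite[Theorem 1.1]{eg}.

\begin{proposition}\label{eg}
If $f$ is the boundary value of a solution on a wedge $\W$ with strongly
noncharacteristic edge $E$, then $\s(v)\geq0$ for all $\s\in WF_p^E(f)$ and
$v\in\G^T_p(\W)$.
\end{proposition}

Among the germs at $p$ of submanifolds to which $\V$ is tangent there is a unique
one of least dimension, the local orbit of $p$ (\cite[\S I.11]{t},
\cite[Chapter III]{ber}). One calls $M$ minimal at $p$ if the local orbit is
open. Of the following two results, the first is Tumanov's theorem \cite{tu},
carried over to hypo-analytic structures by Marson \cite{ma}, and the second is
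\cite[Theorem II.3.3]{t}.

\begin{proposition}\label{tumanov}
Let $M$ be minimal at $p$, let $X\ni p$ be maximally real, and let $u$ be a
continuous solution near $p$. Then $u|_X$ extends holomorphically to a wedge
$W(C,r)$. In particular there is $v\in T_pX$ with $\s(v)>0$ for all
$\s\in WF^X_p(u|_X)$.
\end{proposition}

\begin{proposition}\label{propagate}
Let $u$ be a solution on an open set, and consider an integral curve in this set
of the real part of a section of $\V$. If $u$ vanishes near one point of the
curve, then it vanishes near every point of the curve.
\end{proposition}

Finally, flatness passes from the edge to the interior of a wedge in $\C^m$. This
is seen with the discs used by Pinchuk \cite{pi}. We write $C'\Subset C$ if
$\overline{C'}\setminus\{0\}\subset C$.

\begin{lemma}\label{transfer}
Let $F$ be bounded and holomorphic on $W(C,r)$ and continuous up to $X$. Suppose
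that $F|_X$ is flat along a submanifold $N\subset X$ through $0$. If
$C'\Subset C$ and $r'$ is small, then $|F(z)|\leq C_k\dist(z,N)^k$ on $W(C',r')$
for every $k$.
\end{lemma}

\begin{proof}
Fix a harmonic function $\psi\geq0$ on the unit disc, smooth up to the boundary,
which vanishes on the upper half of the circle and has $\psi(0)=1$. By Harnack's
inequality, $\psi(\z)\geq(1-|\z|)/2$. Let $T$ be the conjugate function operator
on the circle, normalized to give mean zero. For small $(x,\eta)$ the implicit
function theorem in $C^{1,1/2}$ gives a solution of Bishop's equation
$$\xi=x-T(\Upsilon(\xi)+\psi\eta)$$
which depends smoothly on $(x,\eta)$ and equals $x$ when $\eta=0$. Let $b$ be the
holomorphic disc with boundary values $\xi+i\Upsilon(\xi)+i\psi\eta$. Then
$b'=O(|\eta|)$ uniformly. The function
$$R=\Im b-\Upsilon(\Re b)-\psi\eta$$
vanishes on the circle and has Laplacian $O(|\eta|^2)$, so
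$R=O(|\eta|^2(1-|\z|))$. Choose $C''$ with $C'\Subset C''\Subset C$. It follows
that $b$ maps the closed disc into $W(C,r)\cup X$ when $\eta\in C''$ is small.

The center of the disc is $b(0)=x+i\Upsilon(x)+i\eta+iR(0)$, and
$R(0)=O(|\eta|^2)$. By the inverse function theorem, each $z\in W(C',r')$ is such
a center, with $\eta\in C''$ and $|\eta|=O(\dist(z,X))$. The upper half of the
circle is then mapped to points of $X$ at distance $O(\dist(z,N))$ from $N$.
Since $\log|F\circ b|$ is subharmonic,
$|F(z)|^2\leq C_k\dist(z,N)^{k}\sup|F|$ for every $k$.
\end{proof}

\section{Unique Continuation}\label{unique}

We begin with a Schwarz lemma for a smooth curve. Let $\g$ be a smooth curve in
$\C^m$ with $\dot\g(0)\neq0$, and for small $\delta>0$ let
$$\T_\delta=\{\g(s)+tv:\ |s|<\delta,\ 0<t<\delta,\ v\in\C^m,\
|v-i\dot\g(0)|<\delta\}.$$

\begin{theorem}\label{schwarz}
There is an open ball $B\subset\T_\delta$, depending only on $\g$ and $\delta$,
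with the following property. Let $\varphi\leq0$ be plurisubharmonic on
$\T_\delta$, let $\nu>0$, and suppose that $\varphi-\nu\log\dist(\cdot,\g)$ is
bounded above. Then
$$\varphi\leq-\frac{\nu}{2m+2}\qquad\text{on }B.$$
\end{theorem}

\noindent The point is that the conclusion does not involve the upper bound in
the hypothesis.

\begin{proof}
We may assume that $\g(0)=0$ and, after a unitary transformation, that the last
component of $\dot\g(0)$ is not zero. Write $w=s+it$, and let $A(w)$ be a smooth
extension of $\g$ such that $\bar\pa A$ vanishes to infinite order on $t=0$. The
formula
$$z=A(w)+(\z,0),\qquad\z\in\C^{m-1},$$
defines smooth coordinates $(\z,w)$ near $0\in\C^m$. As functions of $z$ they
satisfy the Cauchy--Riemann equations to infinite order on $t=0$.

On $t>0$ the functions $-\log t$ and $|\z|^2/t^2$ are plurisubharmonic in
$(\z,w)$, and their first and second derivatives are $O(t^{-4})$. Their complex
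Hessians with respect to $z$ are therefore bounded below by $-O(t)$. Hence
$$\rho_1=-\log t+|z|^2,\qquad\rho_2=|\z|^2/t^2+|z|^2$$
are plurisubharmonic functions of $z$ for $t>0$ and $|z|$ small. For small $c>0$
the open set
$$D=\{t>0,\ \rho_2<c^2\}$$
is pseudoconvex, since $\max(\rho_1,-\log(c^2-\rho_2))$ is an exhaustion. As
$A(w)=\g(s)+it\dot\g(s)+O(t^2)$, we can also arrange that $D\subset\T_\delta$.
Choose $r,c_1>0$ so that for $|w|<r$ and $t>0$ the ball $B_w$ with center $A(w)$
and radius $c_1t$ lies in $D$. In the rest of the proof $C$ denotes constants
which depend only on the choices made so far.

Suppose that $a\in D$ and $\varphi(a)>-\nu/(2m+2)$. Put
$\varphi_1=(2m+2)\varphi/\nu$, so that $\varphi_1(a)>-1$. The theorem of Ohsawa
and Takegoshi \cite{ot}, for extension from a point of a bounded pseudoconvex
open set, gives a holomorphic function $g$ on $D$ with
\begin{equation}\label{OT}
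g(a)=1,\qquad\int_D|g|^2e^{-\varphi_1}\leq Ce^{-\varphi_1(a)}\leq eC,
\end{equation}
the constant depending only on $m$ and the diameter of $D$. Since
$\varphi_1\leq0$, the mean value inequality and Cauchy's estimates give
\begin{equation}\label{tempered}
|g|\leq Ct^{-m},\qquad|\nabla g|\leq Ct^{-m-1}
\end{equation}
on the ball concentric with $B_w$ and of half its radius. On the other hand, the
hypothesis gives $e^{\varphi_1}\leq C_\varphi t^{2m+2}$ on $B_w$, with a constant
over which we have no control. Using this in (\ref{OT}) we get
\begin{equation}\label{small}
|g(A(w))|\leq C'_\varphi\,t.
\end{equation}

Define $G$ on the disc $|w|<r$ by $G=g\circ A$ for $t>0$ and $G=0$ for $t\leq0$.
By (\ref{small}), $G$ is continuous, and this is the only use made of
(\ref{small}). It follows that the distribution $\bar\pa G$ has no part
concentrated on $t=0$. By (\ref{tempered}) and the flatness of $\bar\pa A$, we
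have $|\bar\pa G|\leq C$. The Cauchy transform $G_1$ of $\bar\pa G$ over the disc
therefore has norm at most $C$ in $C^{1/2}$. The function $G-G_1$ is holomorphic
and satisfies $|G-G_1|\leq C|t|^{-m}$. Since $\log|t|$ is locally integrable, the
mean value inequality for $\log|G-G_1|$ over discs of radius $r/2$ gives
$|G-G_1|\leq C$ for $|w|<r/2$. As $G(0)=0$, we conclude that
$$|G(w)|\leq C|w|^{1/2}\qquad\text{for }|w|<r/4.$$

This constant is independent of $\varphi$, $\nu$ and $a$. Fix $0<t_0<r/4$ with
$Ct_0^{1/2}<1/2$. By (\ref{tempered}) there is a ball $B\subset D$ about
$A(it_0)$, again independent of $\varphi$, $\nu$ and $a$, on which
$|g-G(it_0)|<1/2$. Then $|g|<1$ on $B$. Since $g(a)=1$, the point $a$ is not in
$B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{micro}]
Suppose first that $WF_p^E(f)$ is empty, so that $f=h\circ Z$ near $p$ with $h$
holomorphic. If $h$ were not zero, the lowest order term of its Taylor series
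would be a nonzero homogeneous polynomial vanishing on $dZ(T_pE)$, because $f$ is
flat at $p$. This is impossible, since $dZ(T_pE)$ contains a maximally real
subspace of $\C^m$.

Otherwise some characteristic covector is nonzero on $v=\dot\g(0)$, so
$v\notin\V_pE$. We can complete $v$ to a family of real vectors which gives a
basis of $\C T_pE/\V_pE$. Hence there is a maximally real submanifold
$X\subset E$ which contains $\g$ near $p$. Write $X$ in the form (\ref{graph}).
Proposition~\ref{extend} extends $f|_X$ to a bounded holomorphic function $F$ on
a wedge $W(C,r)$ with $v\in C$, and we may assume that $|F|\leq1$. Choose
$C'\Subset C$ containing $v$, and $r'$ as in Lemma~\ref{transfer}. For small
$\delta$ we have $\T_\delta\subset W(C',r')$. By that lemma,
Theorem~\ref{schwarz} applies to $\varphi=\log|F|$ with every $\nu$. Thus $F$
vanishes on a ball, and hence on $W(C,r)$. So $f|_X=0$ near $p$, and
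Proposition~\ref{cauchy} finishes the proof.
\end{proof}

In the situation of Theorem~\ref{main} the wave-front set may contain opposite
covectors, so Theorem~\ref{micro} does not apply directly. We apply it on a
submanifold which plays the role of a local orbit for the wedge. The local orbit
in $M$ will not do, since $M$ may be minimal because of what happens outside the
wedge.

\begin{lemma}\label{orbit}
Let $(y,t)$ be coordinates on $M$ in which $E=\{t=0\}$ is strongly
noncharacteristic, and let $\W_0=\{t_1>0,\dots,t_l>0\}$. Let $u$ be continuous on
$\overline{\W_0}$ and a solution on $\W_0$. Suppose that $u|_E$ is flat along a
submanifold $N\subset E$, and that $q\in N$ satisfies
\begin{equation}\label{sum}
T_qE=T_qN+\G^T_q(\W_0).
\end{equation}
Then, after a linear change of $y$ and a splitting $y=(y',y'')$, there is a germ
of a submanifold $S=\{y''=H(y',t)\}$ at $q$ such that $\V$ is tangent to $S$ at
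the points of $S\cap\overline{\W_0}$, and $u=0$ at these points.
\end{lemma}

\begin{proof}
Let $\beta(y,\tau)=(y,\tau_1^2,\dots,\tau_l^2)$. The components of $Z\circ\beta$
have independent differentials near $(q,0)$, since this is already so on $E$.
They define a hypo-analytic structure on a full neighborhood of $(q,0)$, whose
bundle we denote by $\widetilde\V$. Off the hyperplanes $\tau_j=0$, the map
$\beta$ is a local isomorphism into $\W_0$, so $u\circ\beta$ is a solution there.
A continuous function which is annihilated by a vector field off a smooth
hypersurface is annihilated by it everywhere, because the boundary terms from the
two sides cancel. Removing the hyperplanes one at a time, we see that
$u\circ\beta$ is a solution of $\widetilde\V$ near $(q,0)$.

Let $O$ be the local orbit of $(q,0)$ for $\widetilde\V$. At that point the
vectors $\pa_{\tau_j}$ belong to $\widetilde\V$, so after a linear change of $y$
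we can write $O=\{y''=h(y',\tau)\}$. The reflections $\tau_j\mapsto-\tau_j$
preserve $Z\circ\beta$ and fix $(q,0)$, so they preserve $O$. Thus $h$ is even in
each $\tau_j$. By Whitney's theorem on even functions \cite{wh},
$h=H(y',\tau_1^2,\dots,\tau_l^2)$ with $H$ smooth. This defines $S$, and
$O=\beta^{-1}(S)$. The bundle $\V$ is tangent to $S$ along $S\cap\W_0$, and by
continuity along $S\cap\overline{\W_0}$. In particular $\V_q\subset\C T_qS$.

Let $m'=\dim S-n$. If $m'=0$, then $u$ is constant on $S\cap\W_0$ near $q$, and
the constant is $u(q)=0$. Suppose that $m'\geq1$. The $dZ_j$ have rank $m'$ on
$\C T_qS$. Choose $m'$ of the $Z_j$ whose differentials are independent there,
and call them $Z'$. They make $S$ a hypo-analytic manifold whose bundle agrees
with $\V$ along $S\cap\overline{\W_0}$.

Put $E'=E\cap S$. From $\C T_qM=\V_q+\C T_qE$ and $\V_q\subset\C T_qS$ we get
$\C T_qS=\V_q+\C T_qE'$. So near $q$, the set $S\cap\W_0$ is a wedge in $S$ with
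strongly noncharacteristic edge $E'$. Moreover $\V_q^{E'}=\V_q^E$, and therefore
\begin{equation}\label{same}
\G_q^T(S\cap\W_0)=\G^T_q(\W_0).
\end{equation}
The function $f=u|_{E'}$ is the boundary value of a solution on this wedge.

In the same way $Z'\circ\beta$ makes $O$ a hypo-analytic manifold, with bundle
$\widetilde\V|_O$, and it is minimal at $(q,0)$. The submanifold
$O\cap\{\tau=0\}$ is $E'$, with the structure it already has. Apply
Proposition~\ref{tumanov} on $O$ to $u\circ\beta$ and a maximally real
submanifold of $E'$. This gives $v_0\in T_qE'$ with $\s(v_0)>0$ for all
$\s\in WF_q^{E'}(f)$.

By (\ref{sum}), applied to $-v_0$, there is $v_1\in\G_q^T(\W_0)$ such that
$v=v_0+v_1$ belongs to $T_qN$. By (\ref{same}), $v$ also belongs to $T_qE'$, and
Proposition~\ref{eg} gives
$$\s(v)\geq\s(v_0)>0\qquad\text{for all }\s\in WF^{E'}_q(f).$$
By (\ref{sum}) and (\ref{same}), $N$ and $E'$ meet transversally in $E$. So $v$
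is the velocity at $q$ of a smooth curve in $N\cap E'$, and $f$ is flat along
this curve. Theorem~\ref{micro} shows that $f=0$ near $q$, and
Proposition~\ref{cauchy} that $u=0$ on $S\cap\W_0$ near $q$.
\end{proof}

The lemma gives no control of the size of $S$ as $q$ varies. Baire's theorem
makes up for this.

\begin{proof}[Proof of Theorem~\ref{main}]
If $E$ is open, then $\G_p^T(\W)=\Re\V_p$ contains $0$. So it suffices to prove
Part 2, allowing $l=0$.

Choose $L\in\G_p^\V(\W)$ with $\Re L\in T_pN$, and write $\W=\{t\in\Co\}$. After
a linear change of $t$, the closed positive orthant lies in $\Co\cup\{0\}$ and
$dt_j(\Im L)>0$ for all $j$. Define $\W_0$ as in Lemma~\ref{orbit}. Then $u$ is
continuous on $\overline{\W_0}$ near $p$, and $L\in\G^\V_p(\W_0)$.

We claim that (\ref{sum}) holds for all $q\in N$ near $p$. Since $N$ is
noncharacteristic, the map $\V_q^E\to T_qE/T_qN$ induced by $\Re$ is onto. Its
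kernels therefore form a vector bundle over $N$. Extend $L$ to a section $L_q$ of
this bundle. For $q$ near $p$ we have $L_q\in\G_q^\V(\W_0)$, and any element of
$\V_q^E$ is moved into $\G_q^\V(\W_0)$ by adding a large multiple of $L_q$. The
claim follows.

Let $Y_1,\dots,Y_{2n}$ be the real and imaginary parts of a local frame of $\V$,
and for $a\in\R^{2n}$ put $Y_a=\sum a_jY_j$. There is a nonempty open cone
$\mathcal A\subset\R^{2n}$ such that $Y_at_j>0$ on a fixed neighborhood of $p$
for all $j$ and all $a\in\mathcal A$. Write
$\mathcal A_\e=\{a\in\mathcal A:|a|<\e\}$. Since $N$ is noncharacteristic, we can
shrink $N$ and choose $\e>0$ so that
$$\Theta(q,a)=\exp(Y_a)\,q$$
is a submersion from $N\times\{|a|<\e\}$ to $M$. It maps $N\times\mathcal A_\e$
into $\W_0$.

Fix $q\in N$ and let $S$ be given by Lemma~\ref{orbit}. On $\overline{\W_0}$ near
$q$ we have $|Y_a(y''-H)|\leq C|a|\,|y''-H|$. By Gronwall's inequality,
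$\Theta(q,a)\in S$ for all sufficiently small $a\in\mathcal A$. Hence $N$ is the
union of the closed sets
$$N_k=\{q\in N:u(\Theta(q,a))=0\text{ for all }a\in\mathcal A_{\e/k}\},
\qquad k=1,2,\dots.$$
By Baire's theorem the union of their interiors is dense in $N$. Let $q$ be
interior to $N_k$ and let $a\in\mathcal A_\e$. Since $\Theta$ is an open map, $u$
vanishes in a neighborhood of $\Theta(q,a/k)$. By Proposition~\ref{propagate} it
vanishes at $\Theta(q,a)$. By continuity, $u$ vanishes on the whole of the open
set $\Omega=\Theta(N\times\mathcal A_\e)$.

Finally fix a small $a\in\mathcal A_\e$. If $x\in\W$ is close to $p$, then
$\exp(Y_a)x\in\Omega$. The integral curve from $x$ to this point stays in $\W$,
because $\Co$ is a convex cone containing the open orthant. So $u(x)=0$ by
Proposition~\ref{propagate}.
\end{proof}

A submanifold of a hypersurface in $\C^m$ is noncharacteristic at a point exactly
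when its tangent space is not contained in the complex tangent space. In the
strictly pseudoconvex case this gives a complete description of the submanifolds
along which a CR function can be flat.

\begin{corollary}\label{hyp}
Let $M$ be a smooth real hypersurface in $\C^m$, $m\geq2$.
\begin{enumerate}
\item A continuous CR function which is flat along a smooth transverse curve
vanishes in a neighborhood of the curve.
\item Let $M$ be strictly pseudoconvex and let $N$ be a submanifold through $p$.
There is a nonzero germ at $p$ of a CR function flat along $N$ if and only if $N$
is complex-tangential near $p$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part 1 is a case of Theorem~\ref{main}. If $N$ has transverse directions
arbitrarily near $p$, then a flat CR function on a connected neighborhood of $p$
vanishes on an open set. Such a neighborhood is a single orbit, so the function
is zero by Proposition~\ref{propagate}. If $N$ is complex-tangential, then it is
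locally a peak set for holomorphic functions smooth up to the boundary
\cite{hs}, \cite{cc}. Thus there is a smooth CR function $g$ near $p$ with
$\Re g\geq0$ which vanishes exactly on $N$, and $\exp(-g^{-1/2})$ is flat along
$N$.
\end{proof}

\section{Two Examples}\label{ex}

In both parts of Theorem~\ref{examples} the curve and the function are
constructed together. Each step raises the order of vanishing at the price of a
small, rapidly oscillating change in the curve.

Let $\B$ be the unit ball of $\C^2$, and let $A^\infty$ be the algebra of
holomorphic functions on $\B$ which are smooth on $\overline\B$. We say that $f$
vanishes to order $\nu$ at a point if its derivatives of order less than $\nu$
vanish there. Fix a small open ball in the $C^1$ norm about the curve
$(e^{is},0)$, $0\leq s\leq1$, and call a smooth curve $\g:[0,1]\to\pa\B$
admissible if it lies in this ball. If the ball is small enough, admissible
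curves are transverse and satisfy
\begin{equation}\label{chord}
\tfrac12|s-s'|\leq|1-\langle\g(s),\g(s')\rangle|\leq2|s-s'|.
\end{equation}
The letters $J$, $J'$, $J''$ will denote finite unions of closed intervals in
$[0,1]$.

\begin{lemma}\label{step1}
For each integer $j\geq1$ there is $c_j>0$ with the following property. Let $\g$
be admissible, let $f\in A^\infty$ vanish to order $20j$ on $\g(J)$, and let
$0<\e<1$. Then there are an admissible curve $\tilde\g$, a function
$\tilde f\in fA^\infty$, and sets $J'\subset J''\subset J$ such that
\begin{enumerate}
\item $\|\tilde\g-\g\|_{C^j}+\|\tilde f-f\|_{C^j(\overline\B)}<\e$, and
$\tilde\g=\g$ outside $J''$;
\item $|J''|\geq c_j|J|$ and $|J'|\geq(1-\e)|J''|$;
\item $\tilde f$ vanishes to order $20(j+1)$ on $\tilde\g(J')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $k=20(j+1)$ and $K=3j+4$. For $\Re\omega\geq0$ and a small $\theta>0$ let
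$$P(\omega)=\exp(1-\sqrt{1+\omega}),\qquad
h(\omega)=-\frac{2K\theta P(\omega)}{\theta+\omega}.$$
These functions and their derivatives decrease faster than any power of
$|\omega|$. We have $P-1=O(|\omega|)$ and $|\theta+\omega|\geq|\omega|$. The real
part of $\theta/(\theta+\omega)$ is positive, and is at least $2/3$ for
$|\omega|\leq\theta/2$. Hence, for small $\theta$ and an absolute constant $C_0$,
\begin{equation}\label{h}
\Re h\leq\frac{C_0K\theta}{(1+|\omega|)^{2}},\qquad\quad
\Re h\leq-K\quad\text{if }|\omega|\leq\theta/2.
\end{equation}

Let $\la$ be large, and let $s_i$ run over the points of $\la^{-1}\mathbb Z$ with
$[s_i-\la^{-1},s_i+\la^{-1}]\subset J$. Put $q_i=\g(s_i)$ and
$\omega_i(z)=\la(1-\langle z,q_i\rangle)$. The function
$|1-\langle z,z'\rangle|^{1/2}$ satisfies the triangle inequality on
$\overline\B$ \cite[5.1.2]{ru}. So by (\ref{chord}), at any $z\in\overline\B$
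there are at most $8R+1$ indices with $|\omega_i|\leq R$. Therefore
$\sum_i(1+|\omega_i|)^{-2}\leq C_1$, an absolute constant. Fix $\theta$,
depending only on $j$, so that (\ref{h}) holds and $C_0C_1Kk\theta\leq1$. From
now on constants may depend on everything except $\la$ and $i$.

For $q=(q',q'')\in\pa\B$ write $q^\perp=(-\overline{q''},\overline{q'})$. Since
$\g$ is transverse, there are polynomials $p_i$ of degree less than $K$, with
uniformly bounded coefficients, such that
$$D_i(z)=\langle z,q_i^\perp\rangle-p_i(\langle z,q_i\rangle)$$
satisfies $D_i(\g(s))=O(|s-s_i|^K)$. Define
$$H_i=\la^{h(\omega_i)}-P(\omega_i)D_i,\qquad\tilde f=f\prod_iH_i^k.$$

We first estimate $\tilde f-f$. By (\ref{h}) we have $|H_i|\leq b_i$ and
$|\pa^\alpha H_i|\leq C_\alpha\la^{2|\alpha|}b_i$, where
$$\log b_i=(C_0K\theta\log\la+C)(1+|\omega_i|)^{-2}.$$
By the choice of $\theta$, $\prod b_i^k\leq C\la$. There are $O(\la)$ factors, so
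Leibniz' rule bounds the $C^j$ norm of $\prod H_i^k$ by $C\la^{3j+1}$. At a point
where $|\omega_i|\leq\la^{1/2}$ for some $i$, we have
$|z-q_i|^2\leq2\la^{-1/2}$. The derivatives of $f$ of order at most $j$ are then
$O(\la^{-19j/4})$, and those of $\tilde f-f$ are $O(\la^{1-7j/4})$. At all other
points each $H_i-1$, with its derivatives, is smaller than any power of $1/\la$.
Thus $\tilde f\to f$ in $C^j(\overline\B)$ as $\la\to\infty$.

Next we move the curve onto the zero set of $H_i$. Put
$$\g(s,\xi)=\sqrt{1-|\xi|^2}\,\g(s)+\xi\,\g(s)^\perp\in\pa\B,\qquad
I_i=\{|s-s_i|\leq\theta/(8\la)\}.$$
For $s\in I_i$ and $\xi\in\C$ with $|\xi|\leq\la^{-2}$ we have
$|\omega_i(\g(s,\xi))|\leq\theta/2$. On this set consider
$$\Phi_i(s,\xi)=\bigl(D_i-\la^{h(\omega_i)}/P(\omega_i)\bigr)(\g(s,\xi)).$$
By (\ref{h}) the second term has $C^{j+1}$ norm $O(\la^{2j+2-K})=O(\la^{-j-2})$.
The first term has bounded derivatives, and its differential in $\xi$ at
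$(s_i,0)$ is the identity. So $\Phi_i$ is bounded in $C^{j+1}$, its differential
in $\xi$ tends uniformly to the identity, and
$\|\Phi_i(\cdot,0)\|_{C^j}=O(\la^{-j-2})$. The implicit function theorem gives a
smooth function $\xi_i$ on $I_i$ with $\Phi_i(s,\xi_i(s))=0$ and
$\|\xi_i\|_{C^j}=O(\la^{-j-2})$.

Let $I_i'\subset I_i$ be the concentric interval of length $(1-\e)|I_i|$. Choose
a cut-off function $\chi_i$, supported in the interior of $I_i$ and equal to $1$
on $I_i'$, with $C^j$ norm $O(\la^j)$. Set
$\tilde\g(s)=\g(s,\chi_i(s)\xi_i(s))$ on $I_i$, and $\tilde\g=\g$ elsewhere. Then
$\tilde\g\to\g$ in $C^j$, and $H_i=0$ on $\tilde\g(I_i')$. For large $\la$ the
lemma holds with $J'=\bigcup I_i'$, $J''=\bigcup I_i$ and $c_j=\theta/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{examples}, Part 1]
Start with $\g_1(s)=(e^{is},0)$, $f_1=z_2^{20}$ and $J_1=[0,1]$, and fix a small
$\e>0$. Suppose that $f_j$ vanishes to order $20j$ on $\g_j(J_j)$. Apply
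Lemma~\ref{step1} to $J_j$, then to the closure of $J_j\setminus J''$, and so on.
Each application leaves the curve unchanged outside its own set $J''$ and
replaces the function by a multiple. So it preserves both the hypothesis on what
remains and the vanishing already gained. The length of what remains decreases
geometrically.

After finitely many steps we obtain $\g_{j+1}$ and $f_{j+1}$, within $2^{-j}\e$
of $\g_j$ and $f_j$ in $C^j$, and a set $J_{j+1}\subset J_j$ with
$|J_j\setminus J_{j+1}|<2^{-j}\e$, such that $f_{j+1}$ vanishes to order
$20(j+1)$ on $\g_{j+1}(J_{j+1})$. The sequences converge in $C^\infty$ to an
admissible curve $\g$ and a function $f\in A^\infty$ with $|f-z_2^{20}|\leq\e$.
All derivatives of $f$ vanish on $\g(\bigcap J_j)$, and
$|\bigcap J_j|\geq1-\e$.
\end{proof}

For the second example write $(x,s)$ for the coordinates of $\C^2$. Let
$\mathcal E$ be the space of entire functions of period $2\pi$ in $s$. For
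$f=\sum_kf_k(x)e^{iks}$ put
$$\|f\|_j=\sum_{k\in\mathbb Z}(1+|k|)^j\sup_{|x|\leq2}|f_k(x)|\,e^{-|k||\Im x|}.$$
This is finite on $\mathcal E$. By Cauchy's estimates on discs of radius
$(1+|k|)^{-1}$, it controls the $C^j$ norm on $[-1,1]\times\R$.

\begin{lemma}\label{step2}
Let $a(s)$ be a real trigonometric polynomial, and let $f\in\mathcal E$ be
divisible by $(x-a(s))^\nu$, where $\nu\geq10j$ and $j\geq1$. Then there are a
real trigonometric polynomial $\tilde a$ and a function $\tilde f\in\mathcal E$
divisible by $(x-\tilde a(s))^{\nu+1}$, with $\|\tilde a-a\|_{C^j}$ and
$\|\tilde f-f\|_j$ as small as we please.
\end{lemma}

\begin{proof}
For small $\rho>0$ consider
$$Q^0(\xi,\vartheta)
=-\frac{2\cos\vartheta}{(\nu+1)\rho}\,(\xi-\rho\cos\vartheta)^{\nu+1}.$$
Its mean over $\vartheta$ is a polynomial of degree $\nu$ of the form
$\xi^\nu+O(\rho)$. For a polynomial $p$ of degree at most $\nu$, let
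$T_\vartheta p$ be the Taylor polynomial of degree $\nu$ of $e^{\xi^2}p(\xi)$ at
$\rho\cos\vartheta$. When $\rho=0$ this operator is invertible and fixes
$\xi^\nu$. So there is $p=\xi^\nu+O(\rho)$ for which $Q=Q^0-T_\vartheta p$ has
mean zero. By construction,
$$p(\xi)+e^{-\xi^2}Q(\xi,\vartheta)
\quad\text{is divisible by}\quad(\xi-\rho\cos\vartheta)^{\nu+1}.$$
The function $Q$ is entire, and its coefficients are $O(1/\rho)$ for
$|\Im\vartheta|\leq1$. Thus $Q=\sum_{l\neq0}Q_l(\xi)e^{il\vartheta}$ with
\begin{equation}\label{Q}
|e^{-\xi^2}Q_l(\xi)|\leq C\rho^{-1}e^{-|l|}e^{2(\Im\xi)^2}.
\end{equation}

Write $D=x-a(s)$ and $f=gD^\nu$. For a large integer $\la$ put $\mu=\la^{1/4}$,
$\rho=\la^{-j}$, and
$$\tilde a=a+\frac\rho\mu\cos\la s,\qquad
\tilde f=g\mu^{-\nu}p(\mu D)+g\mu^{-\nu}e^{-\mu^2D^2}Q(\mu D,\la s).$$
Then $\tilde f$ has the required divisibility, and $\tilde a\to a$ in $C^j$ as
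$\la\to\infty$. The first term of $\tilde f$ differs from $f$ by a combination of
the fixed functions $g,gD,\dots,gD^\nu$ with coefficients $O(\rho)$.

It remains to estimate the second term. For $|x|\leq2$ and $|\Im s|\leq1/\mu$ we
have $2(\Im\mu D)^2\leq8\mu^2|\Im x|+C$. By (\ref{Q}) and a shift of contour, the
contribution of $Q_l$ to the $k$th Fourier coefficient is at most
$$C\mu^{-\nu}\rho^{-1}\exp\bigl(-|l|-|k-l\la|/\mu+8\mu^2|\Im x|\bigr).$$
For large $\la$ and $l\neq0$, either $|k|\geq8\mu^2$ or $|k-l\la|\geq\la/2$. In
both cases
$$8\mu^2|\Im x|\leq|k||\Im x|+|k-l\la|/(2\mu).$$
Summing over $k$ and $l$, we find that the second term has norm at most
$C\la^j\mu^{1-\nu}\rho^{-1}=C\la^{2j+(1-\nu)/4}$, which tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{examples}, Part 2]
Start with $a=0$ and $f=x^{10}$, and apply Lemma~\ref{step2} for
$\nu=10,11,\dots$, with $j=\lfloor\nu/10\rfloor$. Before each step choose a real
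$x_\nu$, within $1/\nu$ of the current $a(0)$, at which the current $f(\cdot,0)$
is not zero. Make all later changes so small that the value at $(x_\nu,0)$ stays
bounded away from zero. If the changes are small enough, the limits are a smooth
function $a$ with $|a|,|a'|<1/2$ and a series $f$ with $\|f\|_j<\infty$ for all
$j$. The function $f$ is smooth on $(-1,1)\times\R$ and flat along
$\g(s)=(a(s),s)$, and $\g(0)\in\operatorname{supp}f$.

The terms with $k\geq0$ and those with $k<0$ sum to bounded holomorphic functions
$F^\pm$ on the wedges $\{\pm\Im s>|\Im x|,\ |x|<2\}$, and $f$ is the sum of their
boundary values. Hence every covector $\s=\s_1dx+\s_2ds$ in the wave-front set of
$f$ has $|\s_1|\leq|\s_2|$, and $\s(\dot\g)=\s_1a'+\s_2\neq0$.
\end{proof}

In this example $F^+$ and $-F^-$ are holomorphic on opposite wedges and have the
same Taylor series at every point of a curve $\g$ in the edge, with
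$\pm i\dot\g$ pointing into the wedges. They nevertheless have no common
holomorphic extension near $\g(0)$. If $\g$ were real-analytic they would have
one, by Boman's theorem and the classical edge of the wedge theorem.

\end{document}
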